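\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\id}{id}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\renewcommand{\phi}{\varphi}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}

\begin{document}
\title{The Smale conjecture for wild spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the weak homotopy type of the space of all injective continuous maps $S^{n-1}\to\R^n$, wild ones included. For every $n\geq 3$ it is that of the homeomorphism group of $\R^n$. In particular, the space of all topological embeddings of $S^2$ in $\R^3$ is weakly equivalent to $O(3)$. For a closed oriented surface in a closed oriented $3$--manifold, we show that the spaces of smooth and of topological embeddings are weakly equivalent. All these spaces of topological embeddings are locally $k$--connected for every $k$. The proof inflates a wild hypersurface to a product, and compares the resulting manifold with the graphs of the collar coordinates of nearby flat hypersurfaces.
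\end{abstract}
\maketitle

\section{Introduction}

This paper concerns families of embeddings in codimension one on which no flatness condition is imposed. Let $M$ be a closed, connected, oriented topological $n$--manifold with $n\geq3$, equipped with a metric $d$. Let $\Sigma$ be a closed, connected, oriented $(n-1)$--manifold. An \emph{embedding} of $\Sigma$ in $M$ is an injective continuous map. We write $\Emb(\Sigma,M)$ for the space of all embeddings, with the supremum metric.

A \emph{collar} is an orientation-preserving embedding $\phi\colon\Sigma\times[-1,1]\to M$, and its \emph{core} is $\phi(\,\cdot\,,0)$. Write $\Col(\Sigma,M)$ for the space of collars, again with the supremum metric. Taking the core defines a map
\[q\colon\Col(\Sigma,M)\to\Emb(\Sigma,M).\]
By Brown's collaring theorem \cite{Br62}, its image consists of the locally flat embeddings. The other embeddings, such as the Alexander horned sphere, are \emph{wild}.

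Families of collars satisfy the isotopy extension theorem, so they can be studied by means of homeomorphism groups. Families in $\Emb(\Sigma,M)$ do not. Along a path of embeddings a round sphere can grow horns, and the fundamental group of its complement changes. Our main theorem says that homotopy groups nevertheless do not see the difference, either globally or locally.

\begin{theorem}\label{thm:main}
Suppose that $n=3$, or that $(M,\Sigma)=(S^n,S^{n-1})$. Then:
\begin{enumerate}
\item For every open set $O\subset\Emb(\Sigma,M)$, the map $q\colon q^{-1}(O)\to O$ is a weak homotopy equivalence.
\item The space $\Emb(\Sigma,M)$ is locally $k$--connected for every $k$.
\item The inclusion of the subspace of locally flat embeddings in $\Emb(\Sigma,M)$ is a weak homotopy equivalence.
\item For every map $F\colon P\to\Emb(\Sigma,M)$ from a compact polyhedron, there is a map $\Phi\colon P\times(0,1]\to\Col(\Sigma,M)$ such that $q\Phi(\,\cdot\,,s)$ converges uniformly to $F$ as $s\to0$.
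\end{enumerate}
\end{theorem}

\subsection{Spheres and surfaces}

One form of the Smale conjecture, proved by Hatcher \cite{Ha}, says that the space of smooth embeddings of $S^2$ in $\R^3$ has the homotopy type of $O(3)$. Does this remain true when all embeddings are admitted? We answer this question in Section~\ref{sec:spheres}.

\begin{theorem}\label{thm:spheres}
For every $n\geq3$, the restriction maps
\[\Homeo(\R^n)\to\Emb(S^{n-1},\R^n)\quad\text{and}\quad\Homeo_+(S^n)\to\Emb(S^{n-1},S^n)\]
are weak homotopy equivalences. In particular, so are
\[O(3)\to\Emb(S^2,\R^3)\quad\text{and}\quad SO(4)\to\Emb(S^2,S^3).\]
\end{theorem}

As an application, Corollary~\ref{cor:bundles} determines which $S^{n-1}$--bundles admit a fibrewise embedding in $\R^n$. In dimension three we treat arbitrary surfaces in Section~\ref{sec:surfaces}.

\begin{theorem}\label{thm:surfaces}
Let $\Sigma$ and $M$ be smooth, of dimensions two and three. The inclusion of the space of smooth embeddings, with the $C^\infty$ topology, in $\Emb(\Sigma,M)$ is a weak homotopy equivalence.
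\end{theorem}

\subsection{Wild embeddings and approximation}

In dimension two there are no wild embeddings, and Yagasaki \cite{Ya} showed that the embedding spaces are Hilbert manifolds. In higher dimensions the classical theory deals with one embedding, or one pair of embeddings, at a time. Locally flat embeddings are dense, by Bing \cite{Bi57} for $n=3$, Ancel--Cannon \cite{AC} for $n\geq5$, and Ancel \cite{An} for $n=4$. The earlier result closest to ours is due to Craggs \cite{Cr}: two sufficiently close piecewise linear approximations to a surface in a $3$--manifold differ by a small ambient isotopy. This accounts for the statements about path components in Theorem~\ref{thm:main} when $n=3$. For the theory of a single embedding in high dimensions, see \cite[Chapter 7]{DV}. We know of no earlier computation of $\pi_k\Emb(S^{n-1},\R^n)$ with $k\geq1$ and $n\geq3$.

The codimension matters. Melikhov \cite[Theorem A]{Me} proved that the Bing sling cannot be joined to a piecewise linear knot by a path of embeddings that avoids a given piecewise linear curve linking it once. So $\Emb(S^1,S^3)$ is not even locally path connected.

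\subsection{Inflation and controlled topology}

To prove Theorem~\ref{thm:main}, we replace a wild hypersurface by a product $\Sigma\times[-1,1]$. By theorems of Hosay, Lininger and Daverman on crumpled cubes, the result is a manifold $Z$. We realise $Z$ in $M\times\R$ as the completed graph of a step function. The coordinate of any thin collar near the hypersurface is a continuous function whose graph is close to $Z$, and we show that it is controlled homotopy equivalent to $Z$. This moves the whole problem into the fixed manifold $Z$, where the hypersurface has become flat.

Several of the tools are borrowed. The comparison of nearby spaces by local contractibility follows Petersen \cite{Pe}, and its combination with controlled topology is familiar from Grove--Petersen--Wu \cite{GPW}. Assembling homeomorphisms into families by local contractibility goes back to Dyer--Hamstrom \cite{DH}. The criterion in Section~\ref{sec:criterion} is essentially that of Kozlowski \cite{Ko}.

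\subsection{Further questions}

The hypothesis on $(M,\Sigma)$ in Theorem~\ref{thm:main} is used only in Proposition~\ref{prop:manifold}, to quote that $Z$ is a manifold. The theorem holds for any other pair for which this is true. Our estimates depend on the dimension of the parameter space, so they do not answer the following.

\begin{question}
Is $\Emb(S^2,\R^3)$ locally contractible? Is it an absolute neighbourhood retract?
\end{question}

\section{A criterion for weak equivalence}\label{sec:criterion}

\begin{definition}
A map $q\colon X\to Y$ to a metric space is \emph{$UV^\infty$} if its image is dense and the following holds. For every $y\in Y$, every neighbourhood $U$ of $y$ and every $k\geq0$, there is a neighbourhood $V\subset U$ of $y$ such that each map $S^k\to q^{-1}(V)$ is null-homotopic in $q^{-1}(U)$.
\end{definition}

Note that $q$ need not be surjective, and that nothing is assumed about the local structure of $Y$. If $q$ is $UV^\infty$, then so is its restriction over any open subset of $Y$, and so are $q\times\id_{(0,1]}$ and $q\colon X\to q(X)$.

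\begin{lemma}\label{lem:lift}
Let $q\colon X\to Y$ be $UV^\infty$. Let $P$ be a locally compact polyhedron of finite dimension, and let $P_0$ be a closed subpolyhedron. Suppose that $F\colon P\to Y$ and $\Phi_0\colon P_0\to X$ satisfy $q\Phi_0=F|_{P_0}$. Then for every open cover $\mathcal U$ of $Y$, the map $\Phi_0$ has an extension $\Phi\colon P\to X$ such that $q\Phi$ and $F$ are $\mathcal U$--close.
\end{lemma}

\begin{proof}
Let $m=\dim P$. Using star refinements, choose open covers $\mathcal U_m=\mathcal U,\mathcal U_{m-1},\dots,\mathcal U_0$ with the following property. For each $V\in\mathcal U_j$, the star $\St(V,\mathcal U_j)$ lies in some $U\in\mathcal U_{j+1}$ such that every map $S^j\to q^{-1}(\St(V,\mathcal U_j))$ is null-homotopic in $q^{-1}(U)$. Triangulate $(P,P_0)$ so that $F$ sends each simplex into a member of $\mathcal U_0$.

We define $\Phi$ over the skeleta so that, for each $j$--simplex $\sigma$, the set $F(\sigma)\cup q\Phi(\sigma)$ lies in a member of $\mathcal U_j$. This holds on $P_0$. It can be arranged at the other vertices because $q(X)$ is dense. Let $\sigma$ be a $(j+1)$--simplex not in $P_0$, and choose $V\in\mathcal U_j$ containing $F(\sigma)$. By induction $q\Phi(\partial\sigma)\subset\St(V,\mathcal U_j)$. Hence $\Phi$ extends over $\sigma$ as required.
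\end{proof}

\begin{proposition}\label{prop:criterion}
Let $q\colon X\to Y$ be $UV^\infty$.
\begin{enumerate}
\item Let $(P,P_0)$ be a compact polyhedral pair, and let $F$ and $\Phi_0$ be as in Lemma~\ref{lem:lift}. Then there is a map $\Phi\colon P\times(0,1]\to X$ such that $\Phi(p,s)=\Phi_0(p)$ for $p\in P_0$, and $q\Phi(\,\cdot\,,s)\to F$ uniformly as $s\to0$.
\item For every open $O\subset Y$, the map $q^{-1}(O)\to O$ is a weak homotopy equivalence.
\item The space $Y$ is locally $k$--connected for every $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), apply Lemma~\ref{lem:lift} to $q\times\id_{(0,1]}$ and $F\times\id_{(0,1]}$, using the cover of $Y\times(0,1]$ by the sets
\[\{(y',s')\mid d(y,y')<s,\ s/2<s'<2s\},\qquad (y,s)\in Y\times(0,1].\]
Then project to $X$. The resulting map satisfies $d(q\Phi(p,s),F(p))<4s$.

Thus $q\Phi$ extends to a homotopy, relative to $P_0$, from $F$ to $q\Phi(\,\cdot\,,1)$. Taking $(P,P_0)=(D^k,S^{k-1})$ for all $k\geq0$, and replacing $Y$ by $O$, gives (2).

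For (3), choose open sets $V\subset U$ as in the definition. By (1), a map $S^k\to V$ is homotopic in $V$ to a map that lifts to $q^{-1}(V)$. It is therefore null-homotopic in $U$.
\end{proof}

So all four parts of Theorem~\ref{thm:main} follow once we show that the core map is $UV^\infty$. For part (3) of the theorem, apply the proposition to both $q$ and $q\colon X\to q(X)$. The image of the core map is dense by \cite{Bi57,AC,An} and \cite{Br62}. The other condition is proved in the next two sections.

\section{Inflating a wild hypersurface}\label{sec:inflate}

Fix $f\in\Emb(\Sigma,M)$. Write $N_r$ for the closed $r$--neighbourhood of $f(\Sigma)$. Give $M\times\R$ the maximum metric, and let $\pi\colon M\times\R\to M$ be the projection.

\subsection{The inflation}

Since $M$ and $\Sigma$ are oriented, $f(\Sigma)$ is two-sided by Alexander duality. That is, it separates some connected open neighbourhood $U$ into two components $U_-$ and $U_+$, and it is the frontier in $U$ of each. We fix the sign of intersection numbers so that the arcs $t\mapsto\phi(x,t)$ of a collar cross its core positively. Label the sides so that a path in $U$ from $U_-$ to $U_+$ has intersection number $+1$ with the cycle $f$.

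Choose a continuous function $\chi\colon M\to[0,1]$ with support in $U$, equal to $1$ on a neighbourhood of $f(\Sigma)$. Define $\tau_f\colon M\sm f(\Sigma)\to[-1,1]$ to be $\pm\chi$ on $U_\pm$, and $0$ outside $U$.

\begin{definition}
The \emph{inflation} of $f$ is the compact set
\[Z=\operatorname{graph}(\tau_f)\cup\big(f(\Sigma)\times[-1,1]\big)\subset M\times\R.\]
We write $\iota\colon\Sigma\times[-1,1]\to Z$ for the embedding $\iota(x,t)=(f(x),t)$.
\end{definition}

A \emph{crumpled $n$--cube} is the closure of a complementary component of an embedded $S^{n-1}$ in $S^n$. The next theorem is due to Hosay and Lininger for $n=3$ \cite{Ho,Li}, and to Daverman for $n\geq5$ \cite{Da77} and $n=4$ \cite{Da87}.

\begin{theorem}\label{thm:crumpled}
Every crumpled $n$--cube can be embedded in $S^n$ so that the closure of its complement is an $n$--ball.
\end{theorem}

\begin{proposition}\label{prop:manifold}
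Under the hypothesis of Theorem~\ref{thm:main}, the inflation $Z$ is a closed $n$--manifold.
\end{proposition}

\begin{proof}
Only the points of $\iota(\Sigma\times\{\pm1\})$ need attention. Near $\iota(\Sigma\times\{1\})$, the space $Z$ is the closure of $U_+$ with an external collar attached along $f(\Sigma)$. By Theorem~\ref{thm:crumpled}, a crumpled cube with an open external collar is homeomorphic to an open subset of $S^n$. This settles the case of spheres.

Suppose that $n=3$ and $x\in\Sigma$. By a theorem of Bing \cite[Theorem 5]{Bi61}, a coordinate ball about $f(x)$ contains a $2$--sphere that coincides with $f(\Sigma)$ near $f(x)$. So the closure of $U_+$ coincides near $f(x)$ with a crumpled cube, and the same argument applies. The negative side is treated in the same way.
\end{proof}

From now on we assume that $Z$ is a manifold.

\subsection{Graphs of thin collars}

Call a collar $\phi$ \emph{$\eta$--thin} if $d(\phi(x,t),f(x))<\eta$ for all $(x,t)$.

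Given a small $r>0$, the core $g$ of a sufficiently thin collar is homotopic to $f$ within $N_r$. Hence $g$ and $f$ have the same intersection numbers with loops in $U$, and with paths in $U$ whose ends lie outside $N_r$. The set $U\sm g(\Sigma)$ has at most two components, since each contains one half of the collar. It follows that there are exactly two, and that they agree with $U_\pm$ outside $N_r$. Denote them by $U_\pm(\phi)$. By our sign convention, $U_+(\phi)$ contains $\phi(\Sigma\times(0,1])$.

For a sufficiently thin collar we can therefore define a continuous function
\[
\tau_\phi(y)=
\begin{cases}
t&\text{if }y=\phi(x,t),\\
\pm\chi(y)&\text{if }y\in U_\pm(\phi)\text{ is not in the image of }\phi,\\
0&\text{if }y\notin U.
\end{cases}
\]
Set $\gamma_\phi(y)=(y,\tau_\phi(y))$ and $\Gamma_\phi=\gamma_\phi(M)$. We record three properties of this construction.
\begin{enumerate}
\item[(G1)] The map $\gamma_\phi\colon M\to M\times\R$ is an embedding with $\pi\gamma_\phi=\id$, and it depends continuously on $\phi$.
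\item[(G2)] If $\phi$ is $\eta$--thin, then $d(\gamma_\phi\phi,\iota)<\eta$.
\item[(G3)] The Hausdorff distance from $\Gamma_\phi$ to $Z$ tends to $0$ with $\eta$, uniformly over all $\eta$--thin collars $\phi$.
\end{enumerate}
For the continuity in (G1), let $\phi_i\to\phi$ and $y_i\to y$. If $y_i=\phi_i(x_i,t_i)$ for all $i$, then $(x_i,t_i)\to\phi^{-1}(y)$ by compactness. If no $y_i$ lies in the image of $\phi_i$, then $y\notin\phi(\Sigma\times(-1,1))$ by a local degree argument. In that case, when $y\in U$, intersection numbers show that $y_i$ and $y$ eventually lie on corresponding sides. In both cases $\tau_{\phi_i}(y_i)\to\tau_\phi(y)$. Property (G2) is immediate. For (G3), the two sets agree outside $N_r\times\R$. Inside $N_r\times\R$, each is close in Hausdorff distance to $f(\Sigma)\times[-1,1]$, by (G2).

A thin collar may be arbitrarily complicated. The point of the next lemma is that its graph satisfies an estimate which depends only on $f$.

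\begin{lemma}\label{lem:contract}
For every $\eps>0$ there is $\eta>0$ such that, if $\phi$ is $\eta$--thin, then every subset of $\Gamma_\phi$ of diameter less than $\eta$ contracts to a point within a subset of $\Gamma_\phi$ of diameter less than $\eps$.
\end{lemma}

\begin{proof}
In this proof, a quantity is \emph{small} if it has a bound that is independent of $\phi$ and tends to $0$ with $\eta$. Fix $r>0$ such that $\chi=1$ on $N_r$ and $f^{-1}$ extends to a map $\rho_0\colon N_r\to\Sigma$. This is possible because $\Sigma$ is an absolute neighbourhood retract.

\begin{claim}
There is a retraction $R_+$ of $N_r$ onto $N_r\cap\tau_\phi^{-1}(1)$ which moves points at small distance from $f(\Sigma)$ by a small amount.
\end{claim}

Let $g=\phi(\,\cdot\,,1)$. The map $\rho_0g$ is at small distance from $\id_\Sigma$, so they are joined by a homotopy with small tracks. By the homotopy extension theorem with estimates, there is a map $\rho\colon N_r\to\Sigma$ at small distance from $\rho_0$ with $\rho g=\id_\Sigma$. Define $R_+$ to be the identity where $\tau_\phi=1$, and $g\rho$ elsewhere. The frontier of $\tau_\phi^{-1}(1)$ in $N_r$ is $g(\Sigma)$, where $g\rho$ is the identity. So $R_+$ is continuous. The estimate holds because $g\rho$ is at small distance from the fixed retraction $f\rho_0$. This proves the claim.

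Now let $A\subset\Gamma_\phi$ have diameter less than $\eta$. Then $\pi(A)$ lies in a small coordinate ball $B\subset M$. If $B$ misses the image of $\phi$, then $\tau_\phi$ has constant sign on each component of $B\cap U$, and $|\tau_\phi|=\chi$ on $B$. So $\gamma_\phi(B)$ is a small contractible set containing $A$. Otherwise $\pi(A)$ is at small distance from $f(\Sigma)$, and there are two cases.

Suppose that $A$ misses $M\times\{\pm1\}$. Then $A=\gamma_\phi\phi(A')$ for some $A'\subset\Sigma\times(-1,1)$. By (G2) the set $\iota(A')$ is small, and hence so is $A'$. Thus $A'$ contracts within a small subset of $\Sigma\times[-1,1]$. By (G2) again, the image of this contraction under $\gamma_\phi\phi$ is small.

Suppose instead that $A$ meets $M\times\{1\}$; the case of $M\times\{-1\}$ is symmetric. Then $\tau_\phi>1-\eta$ on $\pi(A)$. Push $\pi(A)$ along the collar lines into $\tau_\phi^{-1}(1)$. By (G2), this is a small motion in $\Gamma_\phi$. Contract the resulting set in a small ball of $M$, and compose the contraction with $R_+$. We obtain a small contraction on which $\tau_\phi=1$, so its image in $\Gamma_\phi$ is also small.
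\end{proof}

\subsection{From graphs to homeomorphisms}

A map $u\colon M\to Z$ is an \emph{$\alpha$--equivalence} if there is a map $v\colon Z\to M$ with homotopies $uv\simeq\id_Z$ and $vu\simeq\id_M$ such that the tracks of the first, and the images under $u$ of the tracks of the second, have diameter less than $\alpha$.

\begin{theorem}[$\alpha$--approximation theorem]\label{thm:alpha}
Let $Z$ be a closed $n$--manifold with a metric, and let $\beta>0$. There is $\alpha>0$ such that every $\alpha$--equivalence from a closed $n$--manifold to $Z$ is within $\beta$ of a homeomorphism.
\end{theorem}

This is due to Chapman--Ferry \cite{CF} for $n\geq5$ and to Ferry--Weinberger \cite{FW} for $n=4$. For $n=3$ it is Jakobsche's theorem \cite{Ja} combined with the Poincar\'e conjecture, proved by Perelman; see \cite{MT}.

\begin{proposition}\label{prop:single}
For every $\beta>0$ there is $\eta>0$ such that, for every $\eta$--thin collar $\phi$, there is a homeomorphism $h\colon M\to Z$ with $d(h,\gamma_\phi)<\beta$.
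\end{proposition}

\begin{proof}
Fix a retraction $R$ of a compact neighbourhood of $Z$ in $M\times\R$ onto $Z$. By (G3), for sufficiently thin $\phi$ the map $R\gamma_\phi$ is defined and is within $\beta/2$ of $\gamma_\phi$. By Theorem~\ref{thm:alpha}, it suffices to show that for any $\alpha>0$, the restriction $R\colon\Gamma_\phi\to Z$ is an $\alpha$--equivalence for all sufficiently thin $\phi$.

\begin{claim}
For every $\eps>0$ there is $\delta>0$ with the following property. Let $\phi$ be $\delta$--thin, and let $(P,P_0)$ be a compact polyhedral pair of dimension at most $n+1$. Let $a$ be a map from $P$ to the $\delta$--neighbourhood of $Z$ with $a(P_0)\subset\Gamma_\phi$. Then there is a map $a'\colon P\to\Gamma_\phi$ that equals $a$ on $P_0$ and satisfies $d(a,a')<\eps$.
\end{claim}

Triangulate $(P,P_0)$ so that the image of each simplex has diameter less than $\delta$. Send each vertex $w$ outside $P_0$ to a point of $\Gamma_\phi$ nearest to $a(w)$. By (G3), the distance between these two points tends to $0$ with $\delta$. Now extend over the skeleta using Lemma~\ref{lem:contract}. There are at most $n+1$ steps, so the diameters of the images of the simplices also tend to $0$ with $\delta$, independently of $P$ and $\phi$. This proves the claim.

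As before, \emph{small} means bounded by a quantity that tends to $0$ with the thinness $\eta$ of $\phi$. A closed $n$--manifold $Q$ admits maps $Q\to P\to Q$, with $P$ a compact polyhedron of dimension at most $n$, whose composite is homotopic to the identity by a homotopy with tracks as short as we please. Indeed, one can take for $P$ the nerve of a fine cover of order $n+1$.

Apply this to $Z$, and use the claim to move the map $P\to Z$ into $\Gamma_\phi$. We obtain a map $v\colon Z\to\Gamma_\phi$ that moves points by a small amount. Then $Rv$ is at small distance from $\id_Z$. As $Z$ is fixed, they are joined by a homotopy with small tracks.

The map $vR\colon\Gamma_\phi\to\Gamma_\phi$ is likewise at small distance from the identity. Choose maps $i\colon\Gamma_\phi\to P'$ and $j\colon P'\to\Gamma_\phi$ as above, such that the tracks of $ji\simeq\id$, and their images under $vR$, have diameter less than $\eta$. The maps $j$ and $vRj$ are joined by a homotopy with small tracks in $M\times\R$. By the claim, applied to $(P'\times[0,1],P'\times\{0,1\})$, they are joined by such a homotopy in $\Gamma_\phi$. Therefore
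\[\id\simeq ji\simeq vRji\simeq vR\]
in $\Gamma_\phi$, with small tracks. The images of these tracks under $R$ are small as well.
\end{proof}

\section{Families of thin collars}\label{sec:families}

We use the following results on deformations of homeomorphisms. The first is due to \v{C}ernavski\u{\i} \cite{Ce} and Edwards--Kirby \cite{EK}. The second is \cite[Theorem 5.1]{EK}. For the third, see \cite{EK} and \cite[\S6]{Si}. All mapping spaces have the compact-open topology.

\begin{theorem}\label{thm:EK}
Let $Q$ be a manifold without boundary, let $V\subset Q$ be open, and let $C\subset V$ be compact.
\begin{enumerate}
\item If $Q$ is closed, then $\Homeo(Q)$ is locally contractible.
\item Every neighbourhood of the inclusion in the space of embeddings $V\to Q$ contains a smaller neighbourhood that deforms, within the first, into the set of embeddings which are the identity on $C$.
\item Let $e_p\colon V\to Q$, for $p\in D^k$, be a continuous family of embeddings, one of which is the inclusion. Then there is a continuous family of homeomorphisms $h_p$ of $Q$, each isotopic to the identity, with $h_p=e_p$ on $C$.
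\end{enumerate}
\end{theorem}

We keep the notation of Section~\ref{sec:inflate}. The first step is to add parameters to Proposition~\ref{prop:single}.

\begin{lemma}\label{lem:family}
For every $k\geq0$ and $\beta>0$ there is $\eta>0$ with the following property. For every continuous family $\phi_p$, $p\in S^k$, of $\eta$--thin collars, there is a continuous family of homeomorphisms $h_p\colon M\to Z$ with $d(h_p,\gamma_{\phi_p})<\beta$.
\end{lemma}

\begin{proof}
Use Theorem~\ref{thm:EK}(1) to choose positive numbers $\beta_k=\beta,\beta_{k-1},\dots,\beta_0$ with $\beta_j\leq\beta_{j+1}/3$, such that the $3\beta_j$--ball about the identity in $\Homeo(Z)$ contracts within the $(\beta_{j+1}/3)$--ball. Take $\eta$ from Proposition~\ref{prop:single}, applied with $\beta_0$.

Write $\gamma_p=\gamma_{\phi_p}$. By (G1), we can triangulate $S^k$ so that $d(\gamma_p,\gamma_{p'})<\beta_0$ whenever $p$ and $p'$ lie in a common simplex. We construct $h_p$ on the $j$--skeleton with $d(h_p,\gamma_p)<\beta_j$. At the vertices, use Proposition~\ref{prop:single}.

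Let $\sigma$ be a $(j+1)$--simplex with a vertex $w$. For $p\in\partial\sigma$ we have
\[d(h_ph_w^{-1},\id_Z)=d(h_p,h_w)<\beta_j+2\beta_0\leq3\beta_j.\]
So $p\mapsto h_ph_w^{-1}$ extends to a family $g_p\in\Homeo(Z)$, for $p\in\sigma$, within $\beta_{j+1}/3$ of the identity. Set $h_p=g_ph_w$. Then $d(h_p,\gamma_p)<\beta_{j+1}/3+2\beta_0\leq\beta_{j+1}$.
\end{proof}

\begin{theorem}\label{thm:local}
Let $f\in\Emb(\Sigma,M)$ be an embedding whose inflation is a manifold. For every $k\geq0$ and $\eps>0$ there is $\eta>0$ with the following property. Every family of collars over $S^k$ whose cores are within $\eta$ of $f$ is null-homotopic through collars whose cores are within $\eps$ of $f$.
\end{theorem}

\begin{proof}
Put $C=\Sigma\times[-\frac12,\frac12]$. By Theorem~\ref{thm:EK}(1) and (2), there is $\beta$ with $0<\beta<\eps/2$ such that:
\begin{enumerate}
\item[(a)] the $2\beta$--ball about the identity in $\Homeo(M)$ contracts to the identity within the $(\eps/2)$--ball;
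\item[(b)] the set of embeddings $\Sigma\times(-1,1)\to Z$ within $2\beta$ of $\iota$ deforms into the set of embeddings equal to $\iota$ on $C$, through embeddings that are within $\eps/2$ of $\iota$ on $C$.
\end{enumerate}
Choose $\eta\leq\beta$ as in Lemma~\ref{lem:family}.

Let $\phi_p$, $p\in S^k$, be a family with cores within $\eta$ of $f$. Replacing $\phi_p(x,t)$ by $\phi_p(x,\lambda t)$, with $\lambda$ decreasing from $1$, is a homotopy that fixes the cores. So by compactness we may assume that every $\phi_p$ is $\eta$--thin. For the same reason, it is enough to construct a null-homotopy of the restrictions $\phi_p|_C$.

Let $h_p\colon M\to Z$ be given by Lemma~\ref{lem:family}, and fix a point $*\in S^k$. Since $\pi\gamma_{\phi_p}=\id$, we have
\[d(\pi h_p,\id_M)<\beta\qquad\text{and}\qquad d(h_*^{-1},\pi|_Z)<\beta.\]
Hence $h_*^{-1}h_p$ is within $2\beta$ of $\id_M$. By (a), the family $\phi_p$ is homotopic to the family $h_*^{-1}h_p\phi_p$. During this homotopy the cores stay within $\eps/2+\eta<\eps$ of $f$.

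Next, (G2) gives $d(h_p\phi_p,\iota)<\beta+\eta\leq2\beta$. By (b), the family $h_p\phi_p|_C$ is homotopic to the constant family $\iota|_C$, through embeddings $e_{p,s}\colon C\to Z$ within $\eps/2$ of $\iota$. Then $h_*^{-1}e_{p,s}$ is a homotopy from $h_*^{-1}h_p\phi_p|_C$ to the constant family $h_*^{-1}\iota|_C$. Since $\pi\iota(x,0)=f(x)$, its cores satisfy
\[d\big(h_*^{-1}e_{p,s}(x,0),f(x)\big)<\beta+d\big(\pi e_{p,s}(x,0),\pi\iota(x,0)\big)<\eps.\]
All the embeddings in these homotopies preserve orientation, by continuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The core map has dense image, so it is $UV^\infty$ by Proposition~\ref{prop:manifold} and Theorem~\ref{thm:local}. Now apply Proposition~\ref{prop:criterion}.
\end{proof}

\section{The case of spheres}\label{sec:spheres}

\begin{proof}[Proof of Theorem~\ref{thm:spheres}]
Write $S^n=\R^n\cup\{\infty\}$. Let $(G,O)$ be either of the pairs
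\[\big(\Homeo(\R^n),\Emb(S^{n-1},\R^n)\big),\qquad\big(\Homeo_+(S^n),\Emb(S^{n-1},S^n)\big).\]
In both cases $O$ is open in $\Emb(S^{n-1},S^n)$, and $G$ acts on $S^n$. Let $c$ be a radial collar of the unit sphere in $\R^n\sm\{0\}$. For $h\in G$, define a collar $c_h(x,t)=hc(x,\pm t)$, where the sign is the degree of $h$. Its core is $h|_{S^{n-1}}$.

Let $F\colon D^k\to O$ be a map, with a lift $p\mapsto h'_p\in G$ over $S^{k-1}$. We must extend the lift over $D^k$, after a homotopy of $F$ relative to $S^{k-1}$. By Proposition~\ref{prop:criterion}(1) applied over $O$, we may assume that $F(p)$ is the core of a continuous family of collars $\phi_p$, with $\phi_p=c_{h'_p}$ for $p\in S^{k-1}$.

Choose $\lambda\in(0,\frac12)$ and put $C=S^{n-1}\times[-\lambda,\lambda]$. In the Euclidean case, take $\lambda$ so small that no $\phi_p(S^{n-1}\times[-2\lambda,2\lambda])$ contains $\infty$. Fix $p_0\in D^k$. By Brown's Schoenflies theorem \cite{Br60}, the closure of the complement of $\phi_{p_0}(C)$ in $S^n$ consists of two balls. Coning gives $h\in G$ with $c_h=\phi_{p_0}$ on $C$. In the Euclidean case we use $\infty$ as a cone point, and the degree of $h$ is determined by the side on which $\infty$ lies.

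By Theorem~\ref{thm:EK}(3), there is then a continuous family $h_p\in G$, $p\in D^k$, with $c_{h_p}=\phi_p$ on $C$. For $p\in S^{k-1}$, the maps $h_p$ and $h'_p$ have the same degree, so $h_p^{-1}h'_p$ fixes $c(C)$ pointwise. The subgroup of $G$ that fixes $c(C)$ pointwise is contractible, by the Alexander trick centred at $0$ and at $\infty$. Thus $h_p^{-1}h'_p$ extends to a family $g_p$ in this subgroup, for $p\in D^k$. The family $h_pg_p$ is the required lift.

The last assertion of the theorem follows because $O(3)\to\Homeo(\R^3)$ and $SO(4)\to\Homeo_+(S^3)$ are weak equivalences, by Hatcher's theorem and the work of Cerf \cite{Ha,Cf}.
\end{proof}

Every $S^{n-1}$--bundle has an associated $\R^n$--bundle, obtained by replacing each fibre by its open cone.

\begin{corollary}\label{cor:bundles}
Let $\xi$ be a topological $S^{n-1}$--bundle over a finite CW complex $B$, with $n\geq3$. Then $\xi$ admits a fibrewise embedding in $B\times\R^n$, wild or not, if and only if its associated $\R^n$--bundle is trivial. For $n=3$, this happens if and only if $\xi$ is trivial.
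\end{corollary}

\begin{proof}
Fibrewise embeddings are the sections of the bundle associated to $\xi$ with fibre $\Emb(S^{n-1},\R^n)$. Trivialisations of the $\R^n$--bundle are the sections of the associated bundle with fibre $\Homeo(\R^n)$. Restriction is equivariant for $\Homeo(S^{n-1})$, so it defines a map between these bundles. By Theorem~\ref{thm:spheres} it is a weak equivalence on fibres. Hence one bundle has a section if and only if the other does. For $n=3$, the coning map $\Homeo(S^2)\to\Homeo(\R^3)$ is a weak equivalence, since the inclusion of $O(3)$ in each group is one.
\end{proof}

\section{Surfaces in $3$--manifolds}\label{sec:surfaces}

We use the following comparison, which combines the uniqueness of smoothings in dimension three \cite{Mo,Mu} with the theorems of Cerf and Hatcher \cite{Cf,Ha}. Let $W$ and $W'$ be compact smooth $3$--manifolds, with a given diffeomorphism between their boundaries, which may be empty. Then the space of diffeomorphisms $W\to W'$ extending it is weakly equivalent, by inclusion, to the space of homeomorphisms extending it. Prescribing the diffeomorphisms to infinite order along the boundary does not change the weak homotopy type.

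\begin{proof}[Proof of Theorem~\ref{thm:surfaces}]
Smooth embeddings are dense by \cite{Bi57}, and $\Emb(\Sigma,M)$ is locally path connected by Theorem~\ref{thm:main}. So the inclusion is surjective on path components.

Let $k\geq1$, and let $F\colon D^k\to\Emb(\Sigma,M)$ restrict on $S^{k-1}$ to a family of smooth embeddings that is continuous in the $C^\infty$ topology. We must deform $F$, relative to $S^{k-1}$, to such a family. The normal exponential map gives smooth collars over $S^{k-1}$. By Proposition~\ref{prop:criterion}(1), we may assume that they extend to a family of collars $\phi_p$ with cores $F(p)$, for $p\in D^k$.

Fix $p_0\in S^{k-1}$ and put $C=\Sigma\times[-\frac12,\frac12]$. Let $H_p$ be the space of homeomorphisms $h$ of $M$ with $h\phi_{p_0}=\phi_p$ on $C$. By Theorem~\ref{thm:EK}(3), there is a continuous family $h_p\in H_p$, for $p\in D^k$. In particular, the spaces $H_p=h_pH_{p_0}$ form a trivial bundle over $D^k$.

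For $p\in S^{k-1}$, let $D_p$ be the space of diffeomorphisms in $H_p$, with the $C^\infty$ topology. By smooth isotopy extension, these form a bundle over $S^{k-1}$. The comparison above, applied to the exteriors of $\phi_{p_0}(C)$ and $\phi_p(C)$, shows that $D_p\to H_p$ is a weak equivalence. So after a homotopy of the section $h_p$, we may assume that its restriction to $S^{k-1}$ is a section of the bundle of diffeomorphisms. We still have $F(p)=h_pF(p_0)$ for all $p\in D^k$.

Finally, $\Diff(M)\to\Homeo(M)$ is a weak equivalence. Hence the family $h_p$ is homotopic, relative to $S^{k-1}$, to a family of diffeomorphisms. Applying this homotopy to the smooth embedding $F(p_0)$ gives the required deformation of $F$.
\end{proof}

\end{document}
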